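\documentclass[a4paper,10pt,reqno,english]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{url,paralist}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=red,citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{theorem*}{Theorem}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\conv}{\mathrm{conv}}
\DeclareMathOperator{\aff}{\mathrm{aff}}

\begin{document}

\title[The failure of the cascade conjecture]{Intersection patterns of finite sets and the failure of the cascade conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

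\maketitle

\begin{abstract}
\small We disprove Kalai's cascade conjecture from 1974. For a finite set $X\subseteq\R^d$ let $T_i(X)$
consist of the points that lie in the convex hulls of $i$ pairwise disjoint subsets of~$X$. The conjecture,
a strengthening of Tverberg's theorem, asserts that the dimensions of $T_1(X),\dots,T_{|X|}(X)$ have
nonnegative sum. We associate a point set to every uniform hypergraph and bound these dimensions
in terms of the covering number and the colorings of the hypergraph. The projective plane of order three then gives
a counterexample with $117$ integer points in~$\R^{13}$. The sum can be negative and linear in~$|X|$,
and there are counterexamples among the vertex sets of $k$-neighborly polytopes for every~$k$.
For a set of $(r-1)(d+1)+s$ points the conjecture predicts that $\sum_{i\ge r}(\dim T_i(X)+1)\ge s$.
We show that this quantity can be $O(\sqrt s)$.
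\end{abstract}

\section{Introduction}

\noindent
Kalai conjectured in 1974 that Tverberg's theorem is a special case of an inequality between dimensions;
see~\cite{kalai2000}. For a finite set $X\subseteq\R^d$ let $T_i(X)$ be the set of all points that lie in the convex hulls of
$i$ pairwise disjoint subsets of~$X$. Thus $T_1(X)$ is the convex hull of~$X$, the set $T_2(X)$ consists of the Radon points of~$X$,
and $T_1(X)\supseteq T_2(X)\supseteq\cdots$. With the convention $\dim\emptyset=-1$ the \emph{cascade conjecture} states that
$$\sum_{i=1}^{|X|}\dim T_i(X)\ \ge\ 0 .$$
In words, if special position makes one of these sets smaller than expected, then the later ones have to make up for the loss.
No term exceeds~$d$, so the inequality forces $T_r(X)\ne\emptyset$ once $|X|>(r-1)(d+1)$. This is Tverberg's theorem~\cite{tverberg1966}.

The conjecture is among the open problems in the surveys of B\'ar\'any and Sober\'on~\cite{barany2018}
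and of B\'ar\'any and Kalai~\cite{barany2022}. It holds for sufficiently generic point sets by a theorem of Reay~\cite{reay1968}.
Kadari proved it in the plane; see~\cite{barany2022}. Sober\'on~\cite{soberon2026} recently confirmed it
for sets with a zero-dimensional set of Radon points. We show that it is false in general.

Our approach goes through finite set systems. Following Sarkaria~\cite{sarkaria1990}, Frick~\cite{frick2017}
used the constraint method of Blagojevi\'c, Frick, and Ziegler~\cite{blagojevic2014} to turn Tverberg-type theorems into theorems
about colorings of hypergraphs. There each color is recorded by one additional coordinate. We use one coordinate for each
hyperedge instead, and all maps stay affine. The closest earlier construction we know is due to Onn~\cite{onn2001},
see also~\cite{kalai2000}, who encoded the $3$-edge-colorings of a cubic graph as Tverberg partitions of its incidence vectors.
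To such incidence vectors we add $r-1$ points on each negative coordinate axis. Adding one dimension together with $r-1$ points
is a standard step in Tverberg-type theory; see de~Longueville~\cite{longueville2001}. Here it has the effect that the number of
disjoint convex hulls through the origin is limited by the covering number of the hypergraph.

For an $r$-uniform hypergraph $H$ let $\tau(H)$ be the least size of a set of vertices that meets every edge. Let $\rho(H)$ be the
largest number of edges that receive all $r$ colors in a single $r$-coloring of the vertices. The main result is the following;
see Theorem~\ref{thm:hypergraph} and Corollary~\ref{cor:hypergraph}.

\begin{theorem*}
	Let $r\ge2$, and let $H$ be an $r$-uniform hypergraph with $n$ vertices, $d\ge1$ edges, and no isolated vertices.
	Suppose that some set of $r$ vertices is not an edge. Then there is a set $X$ of $n+(r-1)d$ points in~$\R^d$ with
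	$$\sum_{i=1}^{|X|}\dim T_i(X)\ \le\ \rho(H)-\tau(H).$$
\end{theorem*}

The cascade conjecture would therefore imply the combinatorial inequality $\rho(H)\ge\tau(H)$. This inequality is true
for graphs, but it fails for the complements of the lines in a projective plane of order three.
We obtain the following results:
\begin{compactitem}
	\item The cascade conjecture fails for an explicit set of $117$ integer points in~$\R^{13}$; see Theorem~\ref{thm:plane}.
	\item The set $T_r(X)$ can have dimension at most two where the conjecture requires an arbitrarily large dimension;
		see Corollary~\ref{cor:projective}.
	\item For every $d\ge13$ there is a set $X\subseteq\R^d$ of at most $9(d+1)$ points whose dimensions sum to
		at most $-\lfloor\frac{d+1}{14}\rfloor$; see Corollary~\ref{cor:linear}.
	\item For every $k$ the conjecture fails for the vertex set of some $k$-neighborly polytope; see Corollary~\ref{cor:neighborly}.
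	\item For $|X|=(r-1)(d+1)+s$ the conjecture predicts $\sum_{i\ge r}(\dim T_i(X)+1)\ge s$. For every $s\ge3$ and all large $r$
		there are examples where this sum is at most $\sqrt{8s}+1$; see Corollary~\ref{cor:tail}. So the prediction is not even correct
		up to a constant factor.
\end{compactitem}

The proofs are elementary and self-contained. In contrast to the counterexamples to the topological Tverberg
conjecture~\cite{frick2015, mabillard2015}, they use no topology, and divisibility properties of $r$ play no role.
We do not decide the special case of the cascade conjecture in which $T_3(X)$ is empty; see Question~\ref{q:product}.

\section{Tverberg-type theorems and the cascade}
\label{sec:tverberg}

\noindent
In this section we fix notation and derive the form of the conjecture that we will refute. For background we refer
to~\cite{barany2018}. The set $T_i(X)$ is a finite union of convex polytopes, and its dimension is the largest dimension
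of one of them. It will be convenient to write
$$t_i(X)=\dim T_i(X)+1 \qquad\text{and}\qquad c(X)=\sum_{i=1}^{|X|}\dim T_i(X).$$
Then $t_i(X)=0$ precisely if $T_i(X)$ is empty. This is always the case for $i>|X|$, and hence
$$c(X)=\sum_{i\ge1}t_i(X)-|X|.$$

\begin{theorem}[Tverberg~\cite{tverberg1966}]
	If $X\subseteq\R^d$ has at least $(r-1)(d+1)+1$ points, then $t_r(X)\ge1$.
\end{theorem}

Reay~\cite{reay1968} showed that in sufficiently generic position every further point increases the dimension of $T_r(X)$ by one, until
it reaches~$d$. Whether ordinary general position is enough for this is the subject of a conjecture of Reay; see Roudneff~\cite{roudneff2001}
for partial results. Kalai's conjecture makes no assumption on the position of the points.

\begin{conjecture}[Cascade conjecture, Kalai~\cite{kalai2000}]
\label{conj:cascade}
	Every finite set $X\subseteq\R^d$ satisfies $c(X)\ge0$.
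\end{conjecture}

Suppose that $X\subseteq\R^d$ has $(r-1)(d+1)+s$ points. Each of $t_1(X),\dots,t_{r-1}(X)$ is at most $d+1$, so
\begin{equation}
\label{eq:tail}
	c(X)\ \le\ \sum_{i\ge r}t_i(X)-s .
\end{equation}
We call $\sum_{i\ge r}t_i(X)$ the \emph{tail} of the cascade. Conjecture~\ref{conj:cascade} predicts that the tail is at least~$s$.
For $s=1$ this is Tverberg's theorem.

\section{A disproof of the cascade conjecture}
\label{sec:plane}

\noindent
We begin with our smallest example. The same argument will be carried out for arbitrary uniform hypergraphs in Section~\ref{sec:hypergraphs}.

The projective plane over $\F_3$ has $13$ points and $13$ lines. Every line contains four points and thus misses nine. Any two points lie on a
line, and two distinct lines have exactly one point in common. Index the coordinates of $\R^{13}$ by the lines, and let $u_\ell$ be the standard
basis vector of the line~$\ell$. For every point~$p$, every line~$\ell$, and $m=1,\dots,8$ put
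$$a_p=\sum_{\ell'\,:\,p\notin\ell'}u_{\ell'} \qquad\text{and}\qquad b_{\ell,m}=-m\,u_\ell .$$
Let $X_0\subseteq\R^{13}$ be the set of these $13+13\cdot8=117$ distinct points. In each coordinate exactly nine points of $X_0$
are positive and exactly eight are negative.

\begin{lemma}
\label{lem:signs}
	Let $i\ge9$, let $Y_1,\dots,Y_i\subseteq X_0$ be pairwise disjoint, and let $x\in\conv Y_1\cap\dots\cap\conv Y_i$.
	Then $x_\ell\ge0$ for every line~$\ell$. If $x_\ell>0$, then $i=9$ and each $Y_j$ contains exactly one of the nine points
	$a_p$ with $p\notin\ell$.
\end{lemma}

\begin{proof}
	If $x_\ell<0$, then each $Y_j$ contains a point with negative $\ell$-coordinate. This is impossible since there are only eight such points.
	If $x_\ell>0$, then each $Y_j$ contains a point with positive $\ell$-coordinate, and these are the nine points $a_p$ with $p\notin\ell$.
\end{proof}

\begin{lemma}
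\label{lem:plane}
	We have $\dim T_9(X_0)\le2$, $T_{10}(X_0)\subseteq\{0\}$, and $T_{11}(X_0)=\emptyset$.
\end{lemma}

\begin{proof}
	Let $x\in T_9(X_0)$ lie in the convex hulls of the pairwise disjoint sets $Y_1,\dots,Y_9$. Suppose that $x$ has nonzero coordinates at
	three distinct lines $\ell_1,\ell_2,\ell_3$. At most three points of the plane lie on two or more of these lines. So there is a set $Q$ of
	ten points each of which is missed by at least two of the three lines. Any two points $p,q\in Q$ are then missed by a common line~$\ell_k$.
	By Lemma~\ref{lem:signs} the points $a_p$ and $a_q$ belong to different sets among $Y_1,\dots,Y_9$. This cannot hold for all pairs from a set
	of ten points. Hence every point of $T_9(X_0)$ has at most two nonzero coordinates, and $\dim T_9(X_0)\le2$.

	The inclusion $T_{10}(X_0)\subseteq\{0\}$ is immediate from Lemma~\ref{lem:signs}.

	If $T_{11}(X_0)$ is nonempty, there are pairwise disjoint sets $Y_1,\dots,Y_{11}\subseteq X_0$ whose convex hulls all contain the origin. Write $0$ as
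	a convex combination of~$Y_j$. The points $b_{\ell,m}$ have negative coordinate sum, so some point $a_{p_j}\in Y_j$ has positive weight.
	The points $p_1,\dots,p_{11}$ are distinct. Let $\ell$ be the line through the two remaining points of the plane. All nine points outside of $\ell$
	occur among the~$p_j$. For each of these nine indices $j$ the point $a_{p_j}$ has positive $\ell$-coordinate, so $Y_j$ must also contain
	a point with negative $\ell$-coordinate. There are only eight of those, a contradiction.
\end{proof}

\begin{theorem}
\label{thm:plane}
	The set $X_0\subseteq\R^{13}$ satisfies $c(X_0)\le-1$. Thus Conjecture~\ref{conj:cascade} is false.
\end{theorem}

\begin{proof}
	The sets $T_1(X_0),\dots,T_8(X_0)$ have dimension at most~$13$. By Lemma~\ref{lem:plane} the next two sets have dimension at most $2$ and~$0$,
	and the $107$ sets $T_{11}(X_0),\dots,T_{117}(X_0)$ are empty. Therefore
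	$$c(X_0)\le8\cdot13+2+0-107=-1.\qedhere$$
\end{proof}

\section{Generalizations to uniform hypergraphs}
\label{sec:hypergraphs}

\noindent
Let $r\ge2$, and let $H$ be an $r$-uniform hypergraph with a vertex set $V$ of size~$n$ and with $d\ge1$ edges. We assume that every
vertex lies in some edge. A \emph{cover} of $H$ is a set of vertices that meets every edge, and $\tau(H)$ is the least size of a cover.
Given a coloring $V\longrightarrow\{1,\dots,r\}$, an edge is \emph{rainbow} if its $r$ vertices have distinct colors.
The maximum number of rainbow edges, taken over all such colorings, is~$\rho(H)$.

Index the coordinates of $\R^d$ by the edges of~$H$, with standard basis vectors~$u_e$. Fix distinct positive numbers $\gamma_v$ for $v\in V$.
For every vertex~$v$, every edge~$e$, and $m=1,\dots,r-1$ put
$$a_v=\gamma_v\sum_{e'\,:\,v\in e'}u_{e'} \qquad\text{and}\qquad b_{e,m}=-m\,u_e .$$
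The factors $\gamma_v$ only serve to make these points distinct. Denote the set of all these points by~$X(H)$. Its cardinality is
\begin{equation}
\label{eq:size}
	|X(H)|=n+(r-1)d=(r-1)(d+1)+(n-r+1).
\end{equation}

\begin{theorem}
\label{thm:hypergraph}
	The set $X=X(H)$ has the following properties:
	\begin{compactenum}[\rm(i)]
		\item $\dim T_r(X)\le\rho(H)$,
		\item $T_i(X)\subseteq\{0\}$ for $i>r$,
		\item $T_i(X)=\emptyset$ for $i>\max\{r,\,n-\tau(H)\}$.
	\end{compactenum}
\end{theorem}

\begin{proof}
	Let $i\ge r$, let $Y_1,\dots,Y_i\subseteq X$ be pairwise disjoint, and let $x$ lie in all of their convex hulls. Fix an edge~$e$.
	Only $r-1$ points of $X$ have negative $e$-coordinate, so some $Y_j$ contains none of them and $x_e\ge0$. If $x_e>0$, then every $Y_j$ contains one of
	the $r$ points $a_v$ with $v\in e$. In that case $i=r$ and these $r$ points are distributed bijectively among $Y_1,\dots,Y_r$.
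	In particular $x=0$ for $i>r$, which is~(ii).

	For $i=r$ give the vertex $v$ the color $j$ if $a_v\in Y_j$, and color the remaining vertices arbitrarily. We just saw that every edge $e$ with $x_e\ne0$
	is rainbow. So $x$ has at most $\rho(H)$ nonzero coordinates. Hence $T_r(X)$ is contained in a finite union of coordinate subspaces of dimension~$\rho(H)$,
	which proves~(i).

	Now let $i>r$, so that $x=0$. For each $j$ write $0$ as a convex combination of~$Y_j$. The points $b_{e,m}$ have negative coordinate sum,
	so this combination gives positive weight to some point~$a_{v_j}$. The vertices $v_1,\dots,v_i$ are distinct. If $v_j$ lies in an edge~$e$, then
	$Y_j$ has to contain one of $b_{e,1},\dots,b_{e,r-1}$ to cancel the $e$-coordinate of~$a_{v_j}$. Thus every edge contains at most $r-1$ of the
	vertices $v_1,\dots,v_i$. The other $n-i$ vertices therefore form a cover, and $i\le n-\tau(H)$. This proves~(iii).
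\end{proof}

\begin{corollary}
\label{cor:hypergraph}
	If some set of $r$ vertices is not an edge of~$H$, then $c(X(H))\le\rho(H)-\tau(H)$.
\end{corollary}

\begin{proof}
	The complement of an $r$-set that is not an edge is a cover, so $n-\tau(H)\ge r$. By Theorem~\ref{thm:hypergraph} we have
	$$\sum_{i\ge r}t_i(X(H))\le(\rho(H)+1)+(n-\tau(H)-r).$$
	Now apply~\eqref{eq:tail}, where $s=n-r+1$ by~\eqref{eq:size}.
\end{proof}

\begin{remark}
	No counterexample arises in this way from a graph. A spanning forest is $2$-colorable, and its number of edges is $n$ minus the number
	of components. Omitting one vertex from each component leaves a cover of the same size. Hence $\rho(H)\ge\tau(H)$ for $r=2$.
\end{remark}

For larger $r$ the covering number is not bounded by any function of~$\rho(H)$. The following corollary for $h=3$ is the example of
Section~\ref{sec:plane}, up to the factors~$\gamma_v$.

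\begin{corollary}
\label{cor:projective}
	Let $h\ge3$, $r=3^{h-1}$, and $d=\frac12(3^h-1)$. Then there is a set $X$ of $rd$ points in $\R^d$ with $\dim T_r(X)\le2$ and
	$$\sum_{i\ne r,\ 1\le i\le|X|}\dim T_i(X)\le-h .$$
	In particular $c(X)\le2-h$, and Conjecture~\ref{conj:cascade} would require $\dim T_r(X)\ge h$.
\end{corollary}

\begin{proof}
	The vertices of $H$ are the $d$ points of the $(h-1)$-dimensional projective space over~$\F_3$, and its edges are the complements of the $d$ hyperplanes.
	Each edge has $r$ vertices, and no vertex is isolated. Let $X=X(H)$, so that $|X|=rd$.

	Two distinct hyperplanes share $\frac12(3^{h-2}-1)$ points. So given three distinct edges, the number of vertices that lie in at least two of them is at least
	$$\tfrac12(3^h-1)-\tfrac32(3^{h-2}-1)=r+1 .$$
	Any two of these vertices lie together in one of the three edges. If all three edges were rainbow, these vertices would have $r+1$ different colors.
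	Hence $\rho(H)\le2$, and $\dim T_r(X)\le2$ by Theorem~\ref{thm:hypergraph}.

	Any $h-1$ points lie in a hyperplane and so are missed by some edge. Thus $\tau(H)\ge h$. Moreover $d-h\ge r$, since $d-r=\frac12(3^{h-1}-1)\ge h$.
	By Theorem~\ref{thm:hypergraph} the sets $T_i(X)$ have dimension at most $0$ for $r<i\le d-h$ and are empty for $i>d-h$.
	The sum in the statement is therefore at most $(r-1)d-(rd-(d-h))=-h$.
\end{proof}

\begin{remark}
	The bound on $\dim T_r(X)$ comes from a union of many coordinate subspaces. It gives no information on the dimension of $\conv T_r(X)$,
	and we make no claim about variants of the conjecture in which the sets $T_i(X)$ are replaced by their convex hulls.
\end{remark}

\section{Further counterexamples via joins and neighborly polytopes}
\label{sec:neighborly}

\noindent
Two standard operations on point sets do not increase~$c$. The first one shows that the conjecture cannot be saved by an error term that is sublinear in~$|X|$,
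and the second one that it cannot be saved by assuming convex position.

The \emph{join} of finite sets $X\subseteq\R^d$ and $Y\subseteq\R^{d'}$ is the set
$$X*Y=\{(x,0,0)\:|\:x\in X\}\cup\{(0,y,1)\:|\:y\in Y\}\subseteq\R^{d+d'+1}.$$

\begin{lemma}
\label{lem:join}
	For all $i\ge1$ we have $t_i(X*Y)\le t_i(X)+t_i(Y)$. Consequently $c(X*Y)\le c(X)+c(Y)$.
\end{lemma}

\begin{proof}
	A point of $T_i(X*Y)$ has the form $((1-\lambda)x,\lambda y,\lambda)$ with $0\le\lambda\le1$. In each of its $i$ representations as a convex combination,
	the points coming from $Y$ have total weight~$\lambda$. Hence $x\in T_i(X)$ if $\lambda<1$, and $y\in T_i(Y)$ if $\lambda>0$.
	So $T_i(X*Y)$ is contained in the geometric join of $T_i(X)$ and $T_i(Y)$, which has dimension $\dim T_i(X)+\dim T_i(Y)+1$.
	This remains correct if one or both of these sets are empty.
\end{proof}

\begin{corollary}
\label{cor:linear}
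	For every $d\ge13$ there is a set $X$ of at most $9(d+1)$ points that affinely spans $\R^d$ and satisfies $T_{11}(X)=\emptyset$ and
	$c(X)\le-\lfloor\frac{d+1}{14}\rfloor$. If $14$ divides $d+1$, then moreover $\sum_{i\ge1}t_i(X)\le\frac{116}{117}|X|$.
\end{corollary}

\begin{proof}
	Let $k=\lfloor\frac{d+1}{14}\rfloor$. Take the join of $k$ copies of $X_0$ and of $d+1-14k$ copies of the one-point set~$\R^0$, which has $c(\R^0)=0$.
	The result affinely spans $\R^d$ and has $117k+(d+1-14k)\le9(d+1)$ points. The claims follow from Lemma~\ref{lem:join}, Lemma~\ref{lem:plane},
	and Theorem~\ref{thm:plane}.
\end{proof}

The second operation is an iterated one-point suspension. Let $k\ge1$, and let $f_0,\dots,f_k\in\R^k$ be the vertices of a $k$-simplex with barycenter~$0$.
For a finite set $X\subseteq\R^d$ consider the space $\R^d\times(\R^k)^X$. Replace each $x\in X$ by the \emph{group} of $k+1$ points that have $x$
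in the factor~$\R^d$, one of $f_0,\dots,f_k$ in the copy of $\R^k$ indexed by~$x$, and $0$ in all other copies. Call the resulting set $X^{[k]}$.
Recall that a polytope is \emph{$k$-neighborly} if any $k$ or fewer of its vertices form the vertex set of a face.

\begin{lemma}
\label{lem:split}
	We have $c(X^{[k]})\le c(X)$. The set $X^{[k]}$ is the vertex set of a $k$-neighborly polytope, and any $2k+1$ of its points are affinely independent.
\end{lemma}

\begin{proof}
	The only linear dependencies among $f_0,\dots,f_k$ are those with equal coefficients. Hence the coefficients of every affine dependency of $X^{[k]}$ are
	constant on each group. A nonzero affine dependency therefore has at least $k+1$ positive and at least $k+1$ negative coefficients. So any $2k+1$ points are affinely
	independent. Moreover, if $S\subseteq X^{[k]}$ has at most $k$ points, then $\aff S$ does not meet $\conv(X^{[k]}\setminus S)$, because a common point would give a nonzero dependency
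	whose positive coefficients all belong to~$S$. This means that $S$ is the set of points of $X^{[k]}$ on a face of $\conv X^{[k]}$. Applying this also to single points shows that all points
	are vertices.

	Let $i\ge2$, and let $\lambda^1,\dots,\lambda^i$ be the weight vectors of convex combinations of $X^{[k]}$ that have pairwise disjoint supports and represent the same point.
	For $j\ne j'$ the vector $\lambda^j$ is the positive part of the affine dependency $\lambda^j-\lambda^{j'}$, so it is constant on each group. Adding up the weights within
	the groups yields convex combinations of $X$ with pairwise disjoint supports. Thus $T_i(X^{[k]})\subseteq T_i(X)\times\{0\}$, and $t_i(X^{[k]})\le t_i(X)$.
	Finally $t_1(X^{[k]})\le t_1(X)+k|X|$ and $|X^{[k]}|=|X|+k|X|$, so $c(X^{[k]})\le c(X)$.
\end{proof}

Applying Lemma~\ref{lem:split} to $X_0$ gives:

\begin{corollary}
\label{cor:neighborly}
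	For every $k\ge1$ there is a $k$-neighborly polytope with $117(k+1)$ vertices, any $2k+1$ of them affinely independent, whose vertex set $X$ satisfies $c(X)<0$.
\end{corollary}

These sets are not in general position. We do not know whether Conjecture~\ref{conj:cascade} holds for sets in general position, or in dimensions $3\le d\le12$.

\section{Sparse coverings and the tail of the cascade}
\label{sec:tail}

\noindent
In Corollary~\ref{cor:projective} the tail falls short of its predicted value $s$ by an amount that grows like $\log s$. A different choice of hypergraph
makes almost all of the tail disappear. We describe an $r$-uniform hypergraph on $r+b$ vertices by the complements of its edges, which we call \emph{blocks}.
Each block has $b$ elements. A set of vertices is a cover precisely if it is not contained in any block, so $\tau(H)$ is large if the blocks contain all small sets.
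The next lemma shows that $\rho(H)$ is small if the blocks are locally sparse.

\begin{lemma}
\label{lem:sparse}
	Let $H$ be an $r$-uniform hypergraph on $r+b$ vertices, where $r\ge b$. If every set of $2b$ vertices contains at most $K$ blocks, then $\rho(H)\le K$.
\end{lemma}

\begin{proof}
	Consider an $r$-coloring with at least one rainbow edge. Then all $r$ color classes are nonempty, and their sizes exceed $1$ by a total of~$b$.
	Hence the union $W$ of the classes of size at least two has at most $2b$ elements. A rainbow edge contains one vertex of each color, and in particular every
	vertex outside of~$W$. So the block of every rainbow edge is contained in~$W$.
\end{proof}

\begin{lemma}
\label{lem:random}
	Let $1\le g\le b$ be integers. For every sufficiently large $r$ there is an $r$-uniform hypergraph $H$ on $r+b$ vertices, none of them isolated, with
	$\tau(H)\ge b-g+1$ and $\rho(H)\le\frac{2b}{g}$.
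\end{lemma}

\begin{proof}
	Let $n=r+b$. Declare each $b$-element subset of an $n$-element set to be a block, independently with probability $p=n^{-g}(\log n)^2$.
	We keep $b$ and $g$ fixed, let $n$ tend to infinity, and bound the probabilities of three events.

	A given set of size $b-g$ lies in $\binom{n-b+g}{g}$ sets of size~$b$. So the probability that some set of size $b-g$ lies in no block is at most
	$$n^{b}\exp\Big(-p\binom{n-b+g}{g}\Big).$$
	This tends to $0$ because $p\binom{n-b+g}{g}$ grows like a positive multiple of $(\log n)^2$.

	A vertex is isolated if it lies in all blocks. The probability that such a vertex exists is at most $n\exp\big(-p\binom{n-1}{b}\big)$, which tends to $0$ because $b\ge g$.

	Let $K=\lfloor\frac{2b}{g}\rfloor$. The probability that some set of size $2b$ contains $K+1$ blocks is at most
	$$n^{2b}\binom{2b}{b}^{K+1}p^{K+1}.$$
	This tends to $0$ because $g(K+1)>2b$.

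	For large $n$ there is thus a choice of blocks for which none of the three events occurs. Let $H$ have the complements of these blocks as its edges. No vertex is isolated.
	No set of $b-g$ vertices is a cover, so $\tau(H)\ge b-g+1$. Lemma~\ref{lem:sparse} gives $\rho(H)\le K$.
\end{proof}

\begin{theorem}
\label{thm:tail}
	Let $1\le g<s$ be integers. For every sufficiently large $r$ there are an integer $d$ and a set $X$ of $(r-1)(d+1)+s$ points in $\R^d$ such that
	$$\dim T_r(X)\le\frac{2(s-1)}{g},\qquad T_{r+1}(X)\subseteq\{0\},\qquad T_{r+g}(X)=\emptyset .$$
\end{theorem}

\begin{proof}
	Let $H$ be given by Lemma~\ref{lem:random} for $b=s-1$, let $d$ be its number of edges, and let $X=X(H)$. By~\eqref{eq:size} the set $X$ has the stated cardinality.
	Since $(r+b)-\tau(H)\le r+g-1$, the three claims are the three parts of Theorem~\ref{thm:hypergraph}.
\end{proof}

\begin{corollary}
\label{cor:tail}
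	Let $s\ge3$. For every sufficiently large $r$ there are an integer $d$ and a set $X$ of $(r-1)(d+1)+s$ points in $\R^d$ with
	$$\sum_{i\ge r}\big(\dim T_i(X)+1\big)\le\sqrt{8s}+1 .$$
\end{corollary}

\begin{proof}
	Let $b=s-1\ge2$ and $g=\lceil\sqrt{2b}\,\rceil$, so that $g\le b$. For the set $X$ of Theorem~\ref{thm:tail} the term $i=r$ contributes at most $\frac{2b}{g}+1$.
	Each of the next $g-1$ terms contributes at most~$1$, and all later terms vanish. The total is at most $\frac{2b}{g}+g\le2\sqrt{2b}+1$.
\end{proof}

The cascade conjecture says that the dimension of $T_r(X)$ and the number of nonempty sets after it can be traded against each other additively.
Theorem~\ref{thm:tail} shows that the most one can hope for, up to a constant factor, is a multiplicative trade.

\begin{question}
\label{q:product}
	Let $X\subseteq\R^d$ have $(r-1)(d+1)+s$ points, and let $g\ge1$ be such that $T_{r+g}(X)=\emptyset$. Is it true that $g\cdot(\dim T_r(X)+1)\ge s$?
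\end{question}

For $g=1$ this is a consequence of Conjecture~\ref{conj:cascade} that our examples leave intact. Its first instance, $r=2$, asks whether
$\dim T_2(X)<|X|-d-2$ forces a Tverberg partition into three parts.

\end{document}
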